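\documentclass[10pt,reqno]{amsart}
\usepackage[margin=28mm]{geometry}
\usepackage{amsmath,amssymb,enumitem}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem*{rem}{Remark}
\newcommand{\cL}{\mathcal L}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cX}{\mathcal X}
\newcommand{\dd}{\mathsf d}
\newcommand{\eps}{\varepsilon}
\newcommand{\sd}{\operatorname{sd}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\Ent}{\operatorname{Ent}}
\allowdisplaybreaks

\begin{document}
\title[Non-equilibrium fluctuations of Kawasaki dynamics]{Kawasaki dynamics and the non-equilibrium density fluctuations of the Ising lattice gas above the critical temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
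Fluctuating hydrodynamics predicts that the density of a diffusive lattice gas has Gaussian fluctuations around its hydrodynamic limit. Out of equilibrium, the available proofs for exclusion processes need a gradient structure and product reference measures, and for nonlinear diffusion they stop at dimension three. They do not apply to the Kawasaki dynamics of the Ising model.

We prove the prediction for this dynamics, started from a local Gibbs state, in every dimension and at every temperature above the critical one. The finite-dimensional distributions converge at a polynomial rate, for arbitrary positive, reversible, translation-invariant rates of finite range. The proof iterates It\^o's formula along backward flows, gaining a power of the system size in each round.
\end{abstract}
\maketitle

\section{Introduction}

The linear stochastic equation
\begin{equation}\label{SPDE}
\partial_tY=\sum_{i,j}\partial_i\partial_j\big(D_{ij}(\rho)Y\big)+\nabla\cdot\big(\sqrt{2\sigma(\rho)}\,\dot W\big),
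\end{equation}
driven by a space-time white noise $\dot W$, is expected to describe the fluctuations of a diffusive lattice gas around the solution of its hydrodynamic equation
\begin{equation}\label{PDE}
\partial_t\rho=\nabla\cdot\big(D(\rho)\nabla\rho\big),
\end{equation}
see \cite{Spohn}. Here $D$ is the diffusion matrix and $\sigma$ the conductivity. Deriving \eqref{SPDE} for non-constant $\rho$ is a long-standing problem of the theory \cite[Chapter 11]{KL}.

The standard interacting lattice gas is the Ising model with Kawasaki dynamics. Varadhan and Yau \cite{VY} derived \eqref{PDE} for it under a mixing condition, but the corresponding central limit theorem has remained open. The current of this model is in general not a discrete gradient, so $D$ is known only through a variational formula. Its invariant measures are not product measures. Finally, on a torus of side $N$ the current has to be identified up to an error $o(N^{-d/2})$, and no expansion of fixed order achieves this in all dimensions.

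We derive \eqref{SPDE} for all $d\geq1$ and all inverse temperatures $0\leq\beta<\beta_c(d)$. The core of the proof is a self-improving estimate. Informally, if $N^{u}$ bounds the standard deviations of all extensive observables in central limit units, then so does
\begin{equation}\label{informal}
N^{o(1)}\big(1+N^{u-a}\big),
\end{equation}
where $a>0$ depends only on $d$. Starting from the trivial bound, finitely many rounds lead to $u=0$.

\subsection{Related literature}
Early results on non-equilibrium fluctuations use duality or are one-dimensional \cite{FPV,Ravi,CY}. Jara and Menezes \cite{JM} reached $d\leq3$ for a weakly asymmetric simple exclusion process by a sharp relative entropy estimate. The closest result is due to Landim and Sethuraman \cite{LS}, who treat gradient exclusion processes with Bernoulli invariant measures in $d\leq3$. They list higher dimensions and non-gradient systems as open. They allow more general initial laws than we do, and they centre by the solution of \eqref{PDE}. For non-gradient systems with Bernoulli invariant measures, a quantitative hydrodynamic limit and estimates on relaxation to equilibrium are proved in \cite{FGW,GY}. For Gibbs measures, the variance decay $t^{-d/2+\eps}$ in equilibrium is proved in \cite{CCR}.

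Several of our techniques come from elsewhere. Cornalba and Fischer \cite{CF} iterate It\^o's formula along backward heat flows, and control a bad event by a stopping time, to reach arbitrary order for the Dean--Kawasaki equation. We use this scheme in Subsections \ref{ss:rec} and \ref{ss:LE}. Proposition \ref{prop:grad} is a quantitative form of the fluctuation--dissipation decomposition of \cite{VY}, and we prove it by the compactness method of Avellaneda and Lin \cite{AL}. Local entropy inequalities go back to Fritz \cite{Fritz}. Diffusive localisation of conservative semigroups appears in \cite{JLQY,CCR}. Our proof of it uses Carne's Chebyshev expansion \cite{Carne}; see \cite{AAV} for a related many-body argument.

\begin{rem}
The method of \cite{JM,LS} requires the entropy relative to a local Gibbs state to be $o(N^{d/2})$, whereas the bound of \cite{JM} is $O(N^{d-2})$ for $d\geq3$. We use entropy only on boxes of side $N^{2/(d+2)}$, and only to show that rare events remain rare.
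\end{rem}

\section{Main results and summary}

Let $\mathbb T_N=(\mathbb Z/N\mathbb Z)^d$, and let $\eta(t)\in\{0,1\}^{\mathbb T_N}$ be the Markov process with generator
\[
\cL f=\sum_bc_b\nabla_bf,\qquad \nabla_bf(\eta)=f(\eta^b)-f(\eta).
\]
The sum runs over nearest-neighbour bonds, and $\eta^b$ is $\eta$ with the two values on $b$ exchanged. For $\varphi\in C^\infty(\mathbb R^d/\mathbb Z^d)$ set
\[
Y^N_t(\varphi)=N^{-d/2}\sum_x\varphi(x/N)\big(\eta_x(tN^2)-\mathbb E[\eta_x(tN^2)]\big).
\]

\begin{theorem}[Non-equilibrium central limit theorem]\label{main1}
Let $d\geq1$, and let Assumption K1 (temperature and rates) and Assumption K2 (initial state) below hold. Define $\chi,\sigma,D$ by \eqref{GK}. Then \eqref{PDE} has a classical solution with datum $\rho^{\rm in}$. Let $Y$ solve \eqref{SPDE}, starting from an independent white noise of variance $\chi(\rho^{\rm in})$.

There is $a=a(d)>0$ with the following property. For any times $t_1,\dots,t_M\geq0$ and smooth $\varphi_1,\dots,\varphi_M$, the vectors $\mathbf Y^N=(Y^N_{t_i}(\varphi_i))_i$ and $\mathbf Y=(Y_{t_i}(\varphi_i))_i$ satisfy
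\[
\big|\mathbb E e^{\mathrm i\theta\cdot\mathbf Y^N}-\mathbb Ee^{\mathrm i\theta\cdot\mathbf Y}\big|\leq C(1+|\theta|^3)N^{-a},\qquad
\big|\Cov(\mathbf Y^N)-\Cov(\mathbf Y)\big|\leq CN^{-a},
\]
with $C$ independent of $N$ and $\theta\in\mathbb R^M$.
\end{theorem}

Some comments on the statement are in order.
\begin{itemize}[leftmargin=0.9cm]
\item Metropolis and heat-bath rates are covered. No gradient condition or reflection symmetry is assumed. For $d=1$ all positive temperatures are allowed.
\item The field is centred by its exact mean, since deterministic corrections to \eqref{PDE} need not be $o(N^{-d/2})$ in high dimension.
\item The theorem concerns finite-dimensional distributions. We do not address tightness in path space.
\end{itemize}

The main ingredient is that every extensive observable fluctuates on the central limit scale.

\begin{theorem}[Variance of extensive observables]\label{main2}
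In the setting of Theorem \ref{main1}, let $f$ be a local function and $T,\eps>0$. For large $N$, all $t\leq T$ and all $\psi\colon\mathbb T_N\to[-1,1]$, the translates $\tau_xf$ satisfy
\[
\operatorname{Var}\Big(\sum_x\psi(x)\,\tau_xf(\eta(tN^2))\Big)\leq N^{d+\eps}.
\]
\end{theorem}

\subsection{Structure of the paper}
Subsections \ref{ss:not}--\ref{ss:ideas} give the notation, the assumptions and an outline. Subsection \ref{ss:ito} introduces a corrected density field. Theorems \ref{main2} and \ref{main1} are proved in Subsections \ref{ss:rec} and \ref{ss:clt}. The estimate on rare events is proved in Subsection \ref{ss:LE}, independently of these two subsections. Appendix \ref{app} contains the equilibrium estimates and uses only Subsections \ref{ss:not} and \ref{ss:ass}.

\section{Analysis of the non-equilibrium dynamics}

\subsection{Notation}\label{ss:not}
Distances are taken in the supremum norm. We write $S^n$ for the $n$-neighbourhood of a set $S$, and $\cF_S$ for the $\sigma$-field of the sites in $S$. A function has \emph{range} $n$ if it depends only on the sites with $|x|\leq n$. Translations are normalised by $\tau_x\eta_0=\eta_x$. The exchange gradient for an arbitrary pair of sites is $\nabla_{xy}$, and $\dd_xf=f|_{\eta_x=1}-f|_{\eta_x=0}$. For functions of space we put
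\[
\nabla_i\phi(x)=\phi(x+e_i)-\phi(x),\qquad\Delta_{ij}\phi(x)=\nabla_i\phi(x)-\nabla_i\phi(x-e_j).
\]
The number of particles in a cube $\square$ is $n_\square$. We write $\nu_\Lambda=\nu[\,\cdot\,|\cF_{\Lambda^c}]$, and $\Ent_\Lambda$ for the entropy under $\nu_\Lambda$. Relative entropy is $H(\cdot|\cdot)$. The generator $\cL_\Lambda$ keeps only the bonds in $\Lambda$, and $P^\Lambda_t$ is its semigroup. On $\mathbb Z^d$ we write $P_t$.

From now on time is not rescaled and runs over $[0,TN^2]$. We use the scales
\[
r=N^{2/(d+3)}\ \ll\ \ell_*=N^{4/(2d+5)}\ \ll\ R=N^{2/(d+2)}.
\]
Meshes of spatial grids are rounded to powers of two. The exponent $a>0$ depends only on $d$ and may decrease finitely many times.

For a family of functions $F$ bounded by a power of $N$, we write $F\prec A$ if, for all $p<\infty$ and $\eps>0$, we have $\|F\|_p\leq N^\eps A$ for large $N$, uniformly in the family. If $A\geq N^{-C}$, this is the same as saying that each event $\{|F|>N^\eps A\}$ has superpolynomially small probability. We call $F$ \emph{negligible} if $F\prec N^{-K}$ for all $K$.

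\subsection{Assumptions and properties of the Gibbs measures}\label{ss:ass}
Let $\mathsf H=-\sum_{x\sim y}(2\eta_x-1)(2\eta_y-1)$. The Gibbs measure with field $(\lambda_x)$ has weight $\exp(-\beta\mathsf H+\sum_x\lambda_x\eta_x)$. Let $\nu_\rho$ be the Gibbs measure on $\mathbb Z^d$ with density $\rho$, and $\lambda(\rho)$ its constant field.

\smallskip\noindent\textbf{Assumption K1} (Temperature and rates). We have $0\leq\beta<\beta_c(d)$, where $\beta_c(1)=\infty$. The rates are strictly positive, translation invariant and of finite range $R_0\geq2$, and $c_b(\eta^b)=c_b(\eta)e^{\beta\nabla_b\mathsf H(\eta)}$.

\smallskip\noindent\textbf{Assumption K2} (Initial state). The law of $\eta(0)$ is the Gibbs measure with field $\lambda(\rho^{\rm in}(x/N))$, where $\rho^{\rm in}$ is smooth with values in $(0,1)$.

\smallskip
The transport coefficients are $\chi(\rho)=\sum_x\Cov_\rho(\eta_0,\eta_x)$, $D=\sigma/\chi$, and the symmetric matrix $\sigma$ given by
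\begin{equation}\label{GK}
v\cdot\sigma(\rho)v=\inf_{f\text{ local}}\frac12\sum_k\nu_\rho\Big[c_{0,e_k}\Big(v_k(\eta_0-\eta_{e_k})+\sum_x\nabla_{0,e_k}\tau_xf\Big)^2\Big].
\end{equation}

We use the following known facts. In (G2), (G3) and (G5) the constants are uniform over domains, boundary conditions and fields in a bounded range.
\begin{enumerate}[label=(G\arabic*),leftmargin=1.1cm]
\item For every finite domain and every field, changing one boundary spin $y$ changes the marginal on $S$ by at most $Ce^{-c\,{\rm dist}(y,S)}$ in total variation. This is \cite[Corollary to Theorem 1.1]{DSS}, and it is classical for $d=1$. The underlying inequality holds on every graph, so it covers the torus as well.
\item Hence complete analyticity holds \cite{DS}. Conditioning, or changing the field, outside $S^n$ multiplies the marginal on $S$ by $\exp(O(|S|e^{-cn}))$. Cumulants are summable, and log-Laplace transforms of linear statistics are analytic in a fixed neighbourhood of the real fields. In particular $\lambda(\rho)$ is smooth and linear statistics obey the central limit theorem. The local limit theorem \cite{CM} and a tilt of the field give, for constant fields,
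\[
\nu_\square(n_\square=n)\geq c|\square|^{-1/2}\exp\big(-C(n-\nu_\square n_\square)^2/|\square|\big),\qquad0\leq n\leq|\square|.
\]
\item For every partition of $\Lambda$ into blocks $A$, one has $\Ent_\Lambda f\leq C\sum_A\nu_\Lambda[\Ent_Af]$ \cite{CP}. Single sites give the logarithmic Sobolev and Poincar\'e inequalities for the form $\sum_x\nu[(\dd_xf)^2]$. They also give $\log\nu[e^{F-\nu F}]\leq C\sum_x\|\dd_xF\|_\infty^2$.
\item On a cube of side $L$ with constant field, every canonical measure $\mu=\nu_\square(\cdot|n_\square)$ satisfies $\Ent_\mu(f^2)\leq CL^2\sum_{b\subset\square}\mu[(\nabla_bf)^2]$ \cite{Yau,CMR}. The hypothesis of \cite{CMR} is exponential decay of covariances, uniformly in the fields. It follows from (G1) by changing boundary spins one at a time.
\item If the field is constant on an axis-parallel segment $[x,y]$, then $\nu[(\nabla_{xy}f)^2]\leq C|x-y|\sum_{b\subset[x,y]}\nu[(\nabla_bf)^2]$. Moreover $\sigma$ is positive definite \cite{SY,VY}.
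\end{enumerate}

We record two consequences. Let $f$ be centred and of range $n$. Splitting into sublattices of mesh $2n+\log^2N$, and using (G2) and the Marcinkiewicz--Zygmund inequality, we get
\begin{equation}\label{MZ}
\Big\|\sum_x\psi(x)\tau_xf\Big\|_p\leq C_p(n+\log^2N)^{d/2}\|\psi\|_{\ell^2}\|f\|_p\qquad(p\geq2).
\end{equation}
Next let $S$ be a union of boundedly many boxes of radius $L\geq R$, and let the fields of $\nu,\nu'$ differ by $O(L/N)$ on $S^L$. By (G2) and (G3), the marginals on $S$ satisfy
\begin{equation}\label{freeze}
\log\nu\big[(d\nu'/d\nu)^p\big]\leq C_pL^{d+2}N^{-2}=C_p(L/R)^{d+2}.
\end{equation}
For $L\lesssim R$, the relation $\prec$ therefore means the same under $\nu$ and $\nu'$.

\subsection{Main ideas of the proofs}\label{ss:ideas}

\emph{Block 1. The current is almost a gradient.} After adding a corrector of range $r$, the current is a discrete gradient up to a remainder of size $r^{-d-2}$. Neither the corrector nor the potential depends on the density.

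\smallskip\noindent\emph{Block 2. Rare events remain rare.} Bounds of the form $\prec$ on boxes of radius $R$ pass from equilibrium to the true law of the process.

\smallskip\noindent\emph{Block 3. From polynomials to general observables.} It\^o's formula along backward flows expresses a polynomial in the density field through a martingale, polynomials of lower degree, and general observables with a prefactor $N^{-a}$.

\smallskip\noindent\emph{Block 4. From general observables to polynomials.} The equilibrium semigroup is asymptotically compact. Iterating this fact, we replace a general observable by polynomials to any prescribed order, at the cost of enlarging its range by a factor $N^\delta$. Blocks 3 and 4 together give \eqref{informal}.

\subsection{The key step: It\^o calculus for the corrected field}\label{ss:ito}
Let $w_i=c_{0,e_i}(\eta_0-\eta_{e_i})$ be the current, so that $\cL\sum_x\phi(x)\eta_x=\sum_{x,i}\nabla_i\phi(x)\tau_xw_i$. Fix a compact interval $I\subset(0,1)$ containing the range of $\rho^{\rm in}$. The next result is proved in Appendix \ref{app}.

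\begin{proposition}[Gradient decomposition]\label{prop:grad}
We have $D\in C^{1,\alpha}(I)$ for some $\alpha>0$. Let $\Phi'=D$. There are functions $V_i,U_{ij},g_i$ of range $r$, bounded by a power of $N$, with
\begin{equation}\label{FD}
w_i+\cL V_i=\sum_j(1-\tau_{e_j})U_{ij}+g_i,
\end{equation}
for which the following holds under $\nu_\rho$, uniformly in $\rho\in I$. Let $\ell\in[\ell_*,R]$, and let $\psi$ be supported in $\{|x|\leq\ell\}$ with $|\psi|\leq\ell^{-d/2}$.
\begin{enumerate}[label=(\alph*),leftmargin=0.9cm]
\item $\sum_x\psi(x)\tau_xV\prec r^{1/2}$ and $\sum_x\psi(x)\tau_xg\prec r^{-d/2-2}$.
\item If also $|\nabla\psi|\leq\ell^{-d/2-1}$, then $\sum_x\psi(x)\big(\tau_xU-\Phi(\rho)-D(\rho)(\eta_x-\rho)\big)\prec N^{-a}$.
\item Put $\xi_i^k=\delta_{ik}(\eta_0-\eta_{e_k})+\sum_y\nabla_{0,e_k}\tau_yV_i$. Then
\[
\xi\prec1,\qquad\sum_y|y|\,|\nabla_{0,e_k}\tau_yV|\prec r,\qquad\frac12\sum_k\nu_\rho[c_{0,e_k}\xi_i^k\xi_j^k]=\sigma_{ij}(\rho)+O(N^{-a}).
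\]
\end{enumerate}
\end{proposition}

By \cite[Chapter V]{LSU}, equation \eqref{PDE} therefore has a solution $\rho\in C^{1+\alpha/2,2+\alpha}$ with values in $I$. Let $\rho_t(x)$ be the average of $\rho(t/N^2,\cdot/N)$ over the unit cube centred at $x$, and let $\nu_t$ be the Gibbs measure with field $\lambda(\rho_t(x))$. Block 2 is the following statement, proved in Subsection \ref{ss:LE}.

\begin{proposition}[Transfer of rare events]\label{prop:transfer}
For all $k,K_0$ there is $K$ such that, for large $N$, all $t\leq TN^2$ and all events $E$ depending on at most $k$ boxes of radius $R$,
\[
\nu_t(E)\leq N^{-K}\quad\Longrightarrow\quad\mathbb P(\eta(t)\in E)\leq N^{-K_0}.
\]
In particular, for functions of such boxes, $\prec$ under $\nu_t$ implies $\prec$ under the law of $\eta(t)$.
\end{proposition}

Fix $\ell\in[\ell_*,R]$. A \emph{flow} with length $L_s\in[\ell,CN]$ and weight $m_s>0$ is a solution of
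\[
\partial_s\phi_s+\sum_{i,j}D_{ij}\big(\rho(s/N^2,x/N)\big)\partial_i\partial_j\phi_s=0\qquad\text{on }[0,t]\times\mathbb R^d/N\mathbb Z^d
\]
such that $|\partial^j\phi_s|\leq L_s^{-j}m_s$ for $j\leq3$, where $m_s$ varies by a bounded factor over distance $\ell$. A \emph{bump} at $z$ is a function $\ell^{-d/2}\psi((\cdot-z)/\ell)$, with $\psi$ in a fixed finite subset of $C_c^\infty$. By the Gaussian bound and interior Schauder estimates \cite{Friedman}, the solution whose terminal value is a bump at $z$ is a flow with
\begin{equation}\label{weight}
L_s^2=\ell^2+t-s,\qquad m_s(x)=C\ell^{d/2}L_s^{-d}e^{-|x-z|/L_s}.
\end{equation}
In this case $\ell^{-d/2}\sum_xm_s(x)\lesssim1$, $m_s\lesssim\ell^{-d/2}$ and $\int_0^tL_s^{-2}ds\lesssim\log N$.

For a flow, define the plain and corrected fields
\[
Z_s(\phi_s)=\sum_x\phi_s(x)(\eta_x-\rho_s(x)),\qquad X_s=Z_s(\phi_s)+\sum_x\nabla\phi_s(x)\cdot\tau_xV.
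\]
The symbol $\mathsf e_y$ stands for any function of the sites within distance $2\ell$ of $y$ such that $\mathsf e_y\prec1$ under $\nu_s$.

\begin{lemma}\label{lem:ito}
For flows $\phi,\phi'$ with the same length $L=L_s$ and weights $m,m'$,
\begin{gather}
X_s=\ell^{-d/2}\sum_ym(y)\mathsf e_y,\qquad X_s-Z_s(\phi_s)=N^{-a}\ell^{-d/2}\sum_ym(y)\mathsf e_y,\label{size}\\
(\partial_s+\cL)X_s=N^{-a}L^{-2}\ell^{-d/2}\sum_ym(y)\mathsf e_y,\qquad\nabla_{x,x+e_k}X_s=L^{-1}m(x)\mathsf e_x,\label{drift}\\
\sum_bc_b\nabla_bX_s\nabla_bX_s'=2\sum_x\nabla\phi_s\cdot\sigma(\rho_s)\nabla\phi_s'+N^{-a}L^{-2}\sum_ym(y)m'(y)\mathsf e_y.\label{bracket}
\end{gather}
\end{lemma}

\begin{proof}
Insert $1=\sum_y\vartheta(x-y)$ in each sum over $x$, where $\vartheta$ is a smooth probability kernel at scale $\ell$. By \eqref{freeze}, the term with index $y$ may be estimated under $\nu_{\rho_s(y)}$. Then \eqref{size} follows from \eqref{MZ} and Proposition \ref{prop:grad}(a). By \eqref{FD},
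\begin{align*}
(\partial_s+\cL)X_s={}&\sum_x\Delta\phi:\big(\tau_xU-\Phi(\rho_s)-D(\rho_s)(\eta_x-\rho_s)\big)+\sum_x\big(\partial_s\phi+D(\rho_s):\Delta\phi\big)(\eta_x-\rho_s)\\
&+\sum_x\big(\Delta\phi:\Phi(\rho_s)-\phi\,\partial_s\rho_s\big)+\sum_x\nabla\phi\cdot\tau_xg+\sum_x\nabla\partial_s\phi\cdot\tau_xV.
\end{align*}
We give the size of each sum relative to $L^{-2}\ell^{-d/2}\sum_ym(y)\mathsf e_y$. The first is $N^{-a}$ by part (b), because freezing $\rho_s$ at $y$ costs $\ell/N+\ell^{d/2}(\ell/N)^2$. The second is $1/L$, by the equation for $\phi$. For the third, $\partial_s\rho_s$ is the discrete divergence of face averages of the flux in \eqref{PDE}. These equal $\sum_j\nabla_j\Phi_{ij}(\rho_s)+O(N^{-2})$, so summation by parts gives the relative size $\ell^{d/2}L/N^2$. By part (a), the last two have relative sizes $Lr^{-d/2-2}$ and $r^{1/2}/L$. All of these are $O(N^{-a})$.

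By part (c), $\nabla_{x,x+e_k}X_s=\sum_i\nabla_i\phi(x)\tau_x\xi_i^k+rL^{-2}m(x)\mathsf e_x$. This gives the second half of \eqref{drift}. It also gives \eqref{bracket}, since by \eqref{MZ} a block average of $c\,\xi\xi$ differs from its mean by $\prec(r/\ell)^{d/2}$.
\end{proof}

\subsection{Recursive step and proof of Theorem \ref{main2}}\label{ss:rec}
An \emph{admissible sum} at time $t$ and scale $\ell$ is a function $F=\sum_{z\in\mathbb T_N}F_z$, where $F_z\prec1$ under $\nu_t$ and $F_z$ depends on $z+S$. Here $S$ is a union of boundedly many boxes of radius $\ell$, at arbitrary mutual distances. Write $\sd$ for standard deviation. We say that $\mathbf H(u)$ holds if, for every $\delta>0$, all admissible sums with $\ell_*\leq\ell\leq RN^{-\delta}$ satisfy
\[
\sd F(\eta(t))\prec N^u(N\ell)^{d/2}.
\]
At time $0$ this bound holds with $u=0$, by (G2).

\begin{proposition}[Recursive estimate]\label{prop:rec}
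$\mathbf H(u)$ implies $\mathbf H(u')$ with $u'=\max\{u-a,0\}$.
\end{proposition}

\begin{proof}
\textbf{Step 1: polynomials.} Fix $x_1,\dots,x_n$. Let $X^{i,z}$ be the corrected field of the flow ending at time $t$ in a bump at $z+x_i$. We show by induction on $n$ that, for $t'\leq t$ and deterministic $|b_z|\leq1$,
\begin{equation}\label{poly}
\sd\sum_zb_z\prod_{i=1}^nX^{i,z}_{t'}\prec N^{u'}(N\ell)^{d/2}.
\end{equation}
The case $n=0$ is trivial. Apply It\^o's formula on $[0,t']$.

By \eqref{size}, the initial term is a combination of admissible sums whose coefficients have bounded total mass. This uses that the weights \eqref{weight} depend only on positions relative to $z$. The initial term thus obeys \eqref{poly}.

By \eqref{size}, \eqref{drift} and Proposition \ref{prop:transfer}, the jump of the sum across any bond is $\prec\ell^{d/2}/L_s$. So the martingale has variance $\prec N^d\ell^d\int L_s^{-2}ds\prec(N\ell)^d$.

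The drift of one product is
\[
\sum_i(\partial_s+\cL)X^i\prod_{j\neq i}X^j+\sum_{|J|\geq2}\Big(\sum_bc_b\prod_{i\in J}\nabla_bX^i\Big)\prod_{j\notin J}X^j.
\]
For $|J|=2$, the deterministic part of \eqref{bracket} is $O(L_s^{-2})$ and multiplies a product of degree $n-2$, so the induction hypothesis applies. By Lemma \ref{lem:ito}, all other terms give combinations of admissible sums with coefficients of total mass $O(N^{-a}L_s^{-2})$. For $|J|\geq3$ the gain comes from the additional factor $1/L_s$. Now $\mathbf H(u)$ and Minkowski's inequality prove \eqref{poly}. By \eqref{size} and $\mathbf H(u)$, the same bound holds at $t'=t$ with the plain fields $Z_t$ of the bumps.

\textbf{Step 2: expansion of an admissible sum.} Let $F$ be admissible, and take $\delta>0$ so small that $\ell N^{3\delta}\leq R$. For each $z$ let $\Lambda$ be the neighbourhood of $z+S$ of radius of order $\ell N^{2\delta}$. Let $\nu'$ be $\nu_t$ with the field frozen on each component of $\Lambda$. Then $P^\Lambda$ is reversible for $\nu'$. By \eqref{freeze}, $\nu'$ is locally comparable to $\nu_{t'}$ whenever $|t-t'|\leq R^2$.

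We run the cascade of Subsection \ref{ss:cascade} in $L^2(\nu')$ with root $F_z$, with $A=1$, $B^J\asymp N^\delta$, $B^{J'}\asymp N^{2\delta}$, and with a large exponent $q$. For a node $g$ of level $j$, take the conditional expectation $\mathsf Eg$ of Lemma \ref{lem:compact} at scale $\ell_j$, with accuracy $B^{-q}/4$. It depends on finitely many asymptotically Gaussian block masses through a finite partition, whose atoms have probabilities bounded below. Hence there is a polynomial $\cQ g$ in the fields of finitely many bumps at scale $\ell_j$ with $\|\mathsf Eg-\cQ g\|_2\leq B^{-q}\|g\|_2/4$. Its degree is bounded and its coefficients are $O(\|g\|_2)$. This rule satisfies \eqref{rule}. The tree, and the positions of the bumps relative to $z$, do not depend on $z$.

The tree has $\prec2^J\lesssim N^\delta$ nodes. We have $\cQ g\prec1$, and each child has $L^p$ norm at most $2\|g-\cQ g\|_p$. So all nodes are $\prec N^\delta$. By \eqref{tree}, the leaves have $L^2(\nu')$ norm $\prec N^{-\delta q}$.

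Attach the time $t$ to the root. If an inner node $g$ of level $j$ has time $t'$, attach $t'-\ell_j^2$ to its children. It\^o's formula for $P^\Lambda_{t'-s}(g-\cQ g)$ gives
\begin{equation}\label{node}
g(\eta(t'))=\cQ g(\eta(t'))+\sum_{\text{children }g'}g'(\eta(t'-\ell_j^2))+M_z+\text{negligible},
\end{equation}
where $M_z$ is a martingale increment. The last term comes from $\cL-\cL_\Lambda$, and is negligible by \eqref{boundary} and Proposition \ref{prop:transfer}. If $t'<\ell_j^2$, we stop at time $0$ and replace the children by $P^\Lambda_{t'}(g-\cQ g)(\eta(0))$.

\textbf{Step 3: summation over $z$.} The polynomials are handled by Step 1 at scale $\ell_j\lesssim\ell N^\delta$. Recentring their fields at $\rho_{t'}$ only adds bounded constants. The terms at time $0$ are handled by (G2).

By \eqref{node} and Proposition \ref{prop:transfer}, $\mathbb EM_z^2\prec N^{2\delta}$. The martingales $M_z$ and $M_{z'}$ are orthogonal unless they involve a common bond, which for given $z$ happens for $O(\ell^dN^{2d\delta})$ values of $z'$.

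For a leaf $g$, Chebyshev's inequality and Proposition \ref{prop:transfer} give $\mathbb P(|g(\eta(t'))|>N^{-d})\leq N^{-4d}$ once $q$ is large. As $g\prec N^\delta$, the leaves contribute $\prec N^{C\delta}$ to the standard deviation.

Altogether $\sd F(\eta(t))\prec N^{u'+C\delta}(N\ell)^{d/2}$ with $C=C(d)$, and $\delta$ is arbitrary.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Proposition \ref{prop:transfer} and the triangle inequality give $\mathbf H(d/2)$. Finitely many applications of Proposition \ref{prop:rec} give $\mathbf H(0)$. Take $\ell=\ell_*$ and
\[
F_z=\ell^{d/2}\sum_x\vartheta(x-z)\psi(x)\big(\tau_xf-\nu_{tN^2}[\tau_xf]\big).
\]
The sum of the $F_z$ is admissible by (G3), and $\mathbf H(0)$ is the claim.
\end{proof}

\subsection{Proof of Theorem \ref{main1}}\label{ss:clt}
Let $\phi^i$ be the flow with value $N^{-d/2}\varphi_i(\cdot/N)$ at time $t_iN^2$. It has length $N$ and weight $CN^{-d/2}$. Take $\ell=\ell_*$. By \eqref{size}, \eqref{drift} and $\mathbf H(0)$, both $X-Z$ and the time integral of the drift have standard deviation $\prec N^{-a}$. After decreasing $a$, we obtain
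\[
Y^N_{t_i}(\varphi_i)=Z_0(\phi^i_0)-\mathbb EZ_0(\phi^i_0)+M^i+O_{L^2}(N^{-a}),
\]
where $M^i$ is the martingale part of $X^i$, stopped at $t_iN^2$. By \eqref{bracket} and Proposition \ref{prop:transfer}, the predictable brackets differ from
\[
\Sigma^{ij}_s=2\int_0^{s\wedge t_iN^2\wedge t_jN^2}\sum_x\nabla\phi^i_{s'}\cdot\sigma(\rho_{s'})\nabla\phi^j_{s'}\,ds'
\]
by processes whose expected total variation is $O(N^{-a})$. By \eqref{drift}, the cubes of the absolute jumps have expected sum $\prec N^{-1-d/2}$.

Write $\Sigma$ for the final value of $\Sigma_s$. The process $\exp(\mathrm i\theta\cdot M_s-\frac12\theta\cdot(\Sigma-\Sigma_s)\theta)$ has modulus at most one, and It\^o's formula gives
\[
\mathbb E\big|\mathbb E[e^{\mathrm i\theta\cdot M}\,|\,\eta(0)]-e^{-\theta\cdot\Sigma\theta/2}\big|\leq C(1+|\theta|^3)N^{-a}.
\]
By (G2), the initial fields are Gaussian to the same accuracy, with covariance $\sum_x\chi(\rho_0)\phi^i_0\phi^j_0$. Up to the errors of Riemann sums, this matrix plus $\Sigma$ is the covariance of the mild solution of \eqref{SPDE}. Both assertions follow. \qed

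\subsection{Local entropy estimate and proof of Proposition \ref{prop:transfer}}\label{ss:LE}
Let $\psi_z$ be the bump at $z$ at scale $R$ built from a fixed mollifier, and set
\[
T_\Theta=\inf\big\{t:\ \max_z|Z_t(\psi_z)|>\Theta\sqrt{\log N}\big\}.
\]

\begin{lemma}\label{lem:LE}
For all $k,\Theta$ there is $C$ such that $\mathbb P(\eta(t)\in E,\ t<T_\Theta)\leq N\nu_t(E)^{1/C}$ for large $N$ and every event $E$ depending on $k$ boxes of radius $R$.
\end{lemma}

\begin{proof}
\textbf{Step 1: conditioning.} Write the probability as $e^{-\kappa}$. Let $\pi_s$, $s\leq t$, be the law of $\eta(s)$ conditioned on this event, and let $\nu=\nu_t$. Multiplying $c_b$ by $1+O(1/N)$ gives rates $\hat c_b$ that are reversible for $\nu$. The conditioned path law has relative entropy $\kappa$. By Girsanov's formula and Jensen's inequality, $\pi_s$ solves a forward equation with rates $\hat c_b\theta_b(s,\eta)$, and the costs
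\[
\mathcal K_b=\pi_s\big[\hat c_b(\theta_b\log\theta_b-\theta_b+1)\big]
\]
total at most $C\kappa+Cv/N^2$ over any space-time region of volume $v$. Mixing $\pi_s$ with $\nu$, with weight $N^{-10d}$, we may assume that all densities are positive. This does not affect the estimates below.

Let $S$ be the set of centres of the boxes. Let $f_n$ be the density of $\pi_s$ with respect to $\nu$ on $S^n$, and put
\[
\cH_n=\nu[f_n\log f_n],\qquad\cI_n=\sum_{b\subset S^n}\nu\big[(\nabla_b\sqrt{f_{n+1}})^2\big],\qquad\cX(L)=\int_{(t-L^2)_+}^t(\cI_L+L^{-2}\cH_L)\,ds.
\]
By convexity, $\cH_n$ and each term of $\cI_n$ increase with $n$.

\textbf{Step 2: entropy production.} With $u=\log f_n$ we have $\partial_s\cH_n=\sum_b\pi_s[\hat c_b\theta_b\nabla_bu]$. For every $K>0$,
\begin{equation}\label{young}
\pi_s[\hat c_b\theta_b\nabla_bu]\leq K\mathcal K_b+K\pi_s\big[\hat c_b(e^{\nabla_bu/K}-1)\big].
\end{equation}
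If $b^{R_0}\subset S^n$, take $K=4$. The last term is then $-2\nu[\hat c_b\nabla_bf_n^{3/4}\nabla_bf_n^{1/4}]\leq-c\,\nu[(\nabla_b\sqrt{f_n})^2]$.

For the other bonds meeting $S^n$, take $K\geq2$ and $F=f_{n+w}$, where $w$ is a large constant. For $y\geq1$ and $p,p'\geq0$,
\[
p^2(y-1)+p'^2(y^{-1}-1)\leq2p^2(y-1)^2+(p-p')^2,\qquad y^{1/K}-1\leq\tfrac2K(\sqrt y-1).
\]
Symmetrise the last term of \eqref{young} and apply these inequalities with $p^2=F(\eta)$ and $p'^2=F(\eta^b)$. Bound $(\nabla_b\sqrt{f_n})^2$ by its maximum over the values on $b$, which is $\cF_{S^n}$-measurable, and use $\nu[F|\cF_{S^n}]=f_n$. The term is then at most
\[
CK\nu\big[(\nabla_b\sqrt F)^2\big]+CK^{-1}\sum_{x\in b\cap S^n}\nu\big[(\dd_x\sqrt{f_n})^2\big].
\]
Apply Lemma \ref{lem:bdry}, with $y(x)\notin S^n$ at bounded distance from $x$. It bounds the total of the last sums by a constant times $\cH_{n+w}-\cH_n$ plus the Dirichlet form of $\sqrt F$ in a shell of bounded width.

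Choose $K=\eps L$ and average over $n\in[2L,3L]$. Each bond lies in boundedly many shells. Then integrate against a time cutoff that vanishes at $t-4L^2$ and equals one on $[t-L^2,t]$. If $t<4L^2$, the initial entropy appears, and it is $\lesssim\kappa+(L/R)^{d+2}$ by \eqref{freeze}. For $L\geq R$ we get
\begin{equation}\label{cacc}
\cH_L(t)+\cX(L)\leq C\eps\cX(8L)+\frac C{\eps L^2}\int_{(t-4L^2)_+}^t\cH_{4L}\,ds+C\kappa+C(L/R)^{d+2}.
\end{equation}

\textbf{Step 3: a static bound.} Cover $S^{5L}$ by disjoint cubes $\square\subset S^{6L}$ of side $\gamma L\geq R$. By (G2) and (G3),
\[
\cH_{4L}\leq1+C\sum_\square\nu[\Ent_\square f_{8L}].
\]
In each cube replace $\nu_\square$ by the measure $\nu'_\square$ with frozen field. As in \eqref{freeze}, this costs a factor $2$ and an additive term $C(L/R)^{d+2}$. Split the entropy according to $n_\square$. By (G4), the canonical parts sum to at most $C\gamma^2L^2\cI_{8L}+C(L/R)^{d+2}$. By (G2), the entropy of $n_\square$ is at most
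\[
C\log N+C|\square|^{-1}\pi_s\big[(n_\square-\nu'_\square n_\square)^2\big].
\]
Let $\bar\psi$ be $\psi_0$ normalised to have sum one, and write
\[
n_\square-\nu'_\square n_\square=Z_s(\mathbf 1_\square*\bar\psi)+\Xi.
\]
Since $s<T_\Theta$, the first term is $O(|\square|R^{-d/2}\sqrt{\log N})$. The function $\Xi$ depends only on sites within distance $CR$ of $\partial\square$. By (G2), $\sum_x\|\dd_x\Xi\|^2_\infty\lesssim RL^{d-1}$ and $|\nu\Xi|\lesssim L^{d+1}/N$. So (G3) and the entropy inequality give $\pi_s[\Xi^2]\lesssim RL^{d-1}(\cH_{8L}+1)+L^{2d+2}/N^2$. Hence
\begin{equation}\label{static}
\cH_{4L}\leq C\gamma^2L^2\cI_{8L}+C_\gamma(R/L)\cH_{8L}+C_\gamma(L/R)^{d+2}\log N.
\end{equation}

\textbf{Step 4: iteration.} Choose $\eps$ small, then $\gamma$ small, then $C_1$ large. For $C_1R\leq L\leq cN$, the bounds \eqref{cacc} and \eqref{static} yield
\[
\cH_L(t)+\cX(L)\leq8^{-d-3}\cX(8L)+C\kappa+C(L/R)^{d+2}\log N.
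\]
For $L\asymp N$ we have $\cX(L)\lesssim N^d+\kappa$, by \eqref{young} on the whole torus. As $(R/N)^{d+2}N^d=1$, iteration gives $\cH_{C_1R}(t)\lesssim\kappa+\log N$. Since $\pi_t(E)\geq1/2$, the entropy inequality gives $\log(1/\nu(E))\leq C(\kappa+\log N)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:transfer}]
By Lemma \ref{lem:LE}, it is enough to find, for each $K_0$, a $\Theta$ with $\mathbb P(T_\Theta\leq TN^2)\lesssim N^{-K_0}$. Take a time grid of polynomially small mesh, so that with probability $1-N^{-K_0}$ no mesh interval contains two jumps. On this event, if $0<T_\Theta\leq TN^2$, then $|Z_t(\psi_z)|\geq\Theta\sqrt{\log N}-1$ for some $z$ at the last grid time $t<T_\Theta$.

Fix $t,z$, and apply Lemma \ref{lem:ito} with $\ell=R$ to the flow ending in $\psi_z$. By Lemma \ref{lem:LE}, $\mathsf e_y(\eta(s))\mathbf 1_{s<T_\Theta}\prec1$. So on $\{t<T_\Theta\}$, outside an event of superpolynomially small probability,
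\[
Z_t(\psi_z)=Z_0(\phi_0)+M_t+o(1),\qquad\langle M\rangle_t\leq C\int_0^tR^dL_s^{-d-2}ds\leq C,
\]
with $C$ independent of $\Theta$. By \eqref{drift}, jumps larger than $N^{-a}$ have negligible total intensity before $T_\Theta$, so we may remove them from $M$. Freedman's inequality for $M$ and Gaussian concentration for $Z_0(\phi_0)$ bound the probability of the deviation by $CN^{-c\Theta^2}$. The latter also covers the case $T_\Theta=0$. A union bound over $t$ and $z$, with $\Theta$ large, ends the proof.
\end{proof}

\appendix
\section{Estimates for the equilibrium dynamics}\label{app}

All fields below are bounded. Whenever $P^\Lambda$ appears, the field of $\nu$ is constant on each component of $\Lambda$.

\subsection{Diffusive localisation and cascades}\label{ss:cascade}

\begin{lemma}\label{lem:carne}
Let $g$ depend on $S$, and let $S^n\subset\Lambda'\subset\Lambda$ with $n\geq C\log(2|S|)$. For $2\leq p<\infty$,
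\[
\|P^\Lambda_tg-P^{\Lambda'}_tg\|_p\leq C\exp\big(-c_pn/\sqrt{1+t}\big)\|g\|_p.
\]
\end{lemma}

\begin{proof}
By interpolation with $L^\infty$, we may take $p=2$. Let $k=\lceil t\rceil$, $P=P^\Lambda_{t/k}$ and $P'=P^{\Lambda'}_{t/k}$. Both are self-adjoint contractions. The polynomial $x^k$ is the average of the Chebyshev polynomials $\mathsf T_{|j|}(x)$ over the endpoint $j$ of a $k$-step simple random walk. The absolute coefficients of $\mathsf T_j$ sum to at most $3^j$. Hence
\[
\|P^kg-P'^kg\|_2\leq4e^{-j_0^2/2k}\|g\|_2+3^{j_0}\max_{j\leq j_0}\|P^jg-P'^jg\|_2.
\]
Take $j_0=n/C_1$, and run both processes with the same clocks. A discrepancy reaches $S$ by time $j_0$ with probability at most $\omega=|S|e^{-cn}$, uniformly in the initial state and in large $C_1$. By Cauchy--Schwarz and invariance of $\nu$, the maximum is at most $2\sqrt\omega\|g\|_2$. Now take $C_1$ large.
\end{proof}

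We iterate one-step estimates as follows. Fix $q,\eps>0$, a large $B$, and $1\leq A\leq B^{1-\eps}$. Given a set $S$, a large scale $\ell$ and integers $J<J'$, put
\[
\ell_j=B^j\ell,\qquad t_j=A^2\ell_j^2,\qquad\Lambda_j=S^{\ell_j},\qquad\Lambda=\Lambda_{J'}.
\]
A function of \emph{level} $j$ depends on $\Lambda_j^{R_0}$. Suppose that a rule assigns to each $g$ of level $j<J$ a function $\cQ g$ such that $\tilde g=g-\cQ g$ depends on $S^{C_0\ell_j}$ and
\begin{equation}\label{rule}
\|\tilde g\|_p\leq C_0\|g\|_p,\qquad\|P^\Lambda_{t_j}\tilde g\|_p\leq\tfrac12B^{-q}\|g\|_p.
\end{equation}
Here $C_0$ is independent of $A$ and $B$, and $\Lambda$ may be replaced by a larger domain. The \emph{children} of $g$ are $P^{\Lambda_{j+1}}_{t_j}\tilde g$, of level $j+1$, and $(P^{\Lambda_i}_{t_j}-P^{\Lambda_{i-1}}_{t_j})\tilde g$, of level $i$, for $j+2\leq i\leq J'$. They add up to $P^\Lambda_{t_j}\tilde g$. A root of level $0$ generates a tree, which we call the \emph{cascade}. Its leaves are the nodes of level at least $J$.

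By Lemma \ref{lem:carne}, the first child has norm at most $(\frac12B^{-q}+Ce^{-cB/A})\|g\|_p$. The child of level $i\geq j+2$ has norm at most $C\exp(-cB^{i-j-1}/A)\|g\|_p$. So for large $B$ the quantity $B^{q\cdot{\rm level}}\|\cdot\|_p$, summed over the children, does not exceed its value at the parent. Consequently
\begin{equation}\label{tree}
\sum_{g\text{ of level }j}\|g\|_p\leq B^{-qj}\|{\rm root}\|_p,\qquad\sum_{\text{leaves }g}\|g\|_p\leq B^{-qJ}\|{\rm root}\|_p.
\end{equation}
The operator $\cL-\cL_\Lambda$ annihilates $P_s^{\Lambda_{J'-1}}\tilde g$. Thus Lemma \ref{lem:carne} also gives
\begin{equation}\label{boundary}
\|(\cL-\cL_\Lambda)P^\Lambda_s\tilde g\|_p\leq C|\Lambda|\exp(-cB^{J'-J})\|\tilde g\|_p\qquad\text{for }s\lesssim t_J.
\end{equation}

\subsection{Compactness}

\begin{lemma}\label{lem:bdry}
Let $F$ be a probability density and $f=\nu[F|\cF_S]$. Let $x\mapsto y(x)\notin S$ be a map of bounded multiplicity on a subset of $S$. Summing over this subset,
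\[
\sum_x\nu\big[(\dd_x\sqrt f)^2\big]\lesssim\sum_x\nu\big[(\nabla_{x,y(x)}\sqrt F)^2\big]+\nu[F\log(F/f)].
\]
For arbitrary $F\in L^2(\nu)$, we have $\sum_x\|\dd_xf\|_2^2\lesssim\sum_x\|\nabla_{x,y(x)}F\|_2^2+\|F\|_2^2$.
\end{lemma}

\begin{proof}
Let $\nu^x=\nu[\,\cdot\,|\cF_{S\setminus\{x\}}]$ and $y=y(x)$. The bounded function
\[
\zeta_x=\eta_x(1-\eta_y)\frac{\nu(\eta^{xy})}{\nu(\eta)}-(1-\eta_x)\eta_y
\]
depends only on $x,y$ and their neighbours. It satisfies $\nu^x[\zeta_xG]=\nu^x[(1-\eta_x)\eta_y\nabla_{xy}G]$ for all $G$. Thus $\bar\zeta_x=\nu[\zeta_x|\cF_S]$ is centred under $\nu^x$, and it is at most $-c$ when $\eta_x=0$.

Put $\pi=F\nu$ and $\omega_x=\pi[\zeta_x|\cF_S]-\bar\zeta_x$. Then
\[
c|\dd_xf|\leq|\nu^x[\bar\zeta_xf]|\leq|\nu^x[\zeta_xF]|+|\nu^x[f\omega_x]|.
\]
Cauchy--Schwarz and $(\dd_x\sqrt f)^2\lesssim(\dd_xf)^2/\nu^x[f]$ give
\[
(\dd_x\sqrt f)^2\lesssim\nu^x[(\nabla_{xy}\sqrt F)^2]+\nu^x[f\omega_x^2].
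\]
Given $\cF_S$, the sum $\sum_x\omega_x\zeta_x$ is sub-Gaussian with parameter $C\sum_x\omega_x^2$, by (G3). The entropy inequality then gives $\sum_x\omega_x^2\lesssim H(\pi(\cdot|\cF_S)\,|\,\nu(\cdot|\cF_S))$. This proves the first claim, and the second is its linearisation at $F=1$.
\end{proof}

Let $S$ be a union of at most $k$ cubes of a grid of mesh $\ell$, subdivided into cubes $\square$ of side $\theta\ell$. Put $Y_\square=|\square|^{-1/2}(n_\square-\nu n_\square)$. Let $\mathsf E$ be the conditional expectation given all $Y_\square$, each truncated at $\pm1/\eps$ and rounded down to $\eps\mathbb Z$.

\begin{lemma}\label{lem:compact}
Let $\Lambda\supset S^{C(k)\ell}$. For all $\delta,s>0$ and $2\leq p<\infty$, if $\theta$ and then $\eps$ are small, and $\ell$ is large, then
\[
\|P^\Lambda_{s\ell^2}(g-\mathsf Eg)\|_p\leq\delta\|g\|_p\qquad\text{for all }g\text{ depending on }S.
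\]
\end{lemma}

\begin{proof}
By interpolation we take $p=2$. By duality we must show that $\nu[F|\cF_S]$ is close to a function of the rounded masses, where $F=P^\Lambda_{s\ell^2}G$ and $\|G\|_2=1$. The spectral theorem gives $\sum_{b\subset\Lambda}\|\nabla_bF\|_2^2\lesssim\ell^{-2}$.

\textbf{Step 1: truncation.} Let $f=\nu[F|\cF_{S^\ell}]$. Choose an axis-parallel $z$ with $|z|\lesssim\ell$ such that $S^\ell+z$ misses $S^\ell$. Lemma \ref{lem:bdry} with $y(x)=x+z$, together with (G5), gives
\begin{equation}\label{glauber}
\sum_x\|\dd_xf\|_2^2\lesssim1.
\end{equation}
For bonds away from the boundary of $S^\ell$, Jensen's inequality gives $\|\nabla_bf\|_2\leq\|\nabla_bF\|_2$. By (G3), $\Ent(f^2)\lesssim1$. So, at a small cost in $L^2$, we may truncate $f$ at a large constant $M$. This preserves both gradient bounds.

\textbf{Step 2: corridors.} Let $\mathcal C$ be the set of sites within $\ell^{1/2}$ of a face of some $\square$. For any $x\neq y$ we have $\|\dd_xf\|_2\lesssim\|\nabla_{xy}f\|_2+\|\dd_yf\|_2$. Average the square over $y=x+j(1,\dots,1)$ with $1\leq j\leq\ell^{3/4}$. By (G5) and \eqref{glauber},
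\[
\sum_{x\in\mathcal C}\|\dd_xf\|_2^2\lesssim\ell^{-1/2}+\ell^{-1/4}.
\]
By (G3), $f$ is within $o(1)$ of $f'=\nu_{\mathcal C}f$. The function $f'$ depends on the interiors $\square^\circ=\square\setminus\mathcal C$ and on $O=S^\ell\setminus(S\cup\mathcal C)$. By (G2), the joint law of these blocks has density $1+o(1)$ with respect to the product of their laws.

\textbf{Step 3: rounding the mass.} Let $\Pi_\square=\nu[\,\cdot\,|n_\square,\cF_{\square^c}]$. By (G4), $\sum_\square\|f-\Pi_\square f\|_2^2\lesssim\theta^2$.

Let $o_x$ be the conditional odds of $\eta_x=1$ given all other sites, and put $b_x=\eta_x-(1-\eta_x)o_x$. Then $\nu[b_xG]=\nu[\eta_x\dd_xG]$. Take $G=f\Psi(n_\square)$, where $\Psi$ may also depend on $\square^c$, and sum over $x\in\square$:
\[
\nu\big[n_\square f\,(\Psi(n_\square)-\Psi(n_\square-1))\big]=\nu\Big[f\Psi(n_\square)\sum_xb_x\Big]-\sum_x\nu[\eta_x\dd_xf\,\Psi(n_\square-1)].
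\]
The right side is $O(|\square|^{1/2}\|\Psi\|_\infty)$, by (G3) and \eqref{glauber}. Replacing the factor $n_\square$ on the left by its mean costs the same amount. So the sequence $n\mapsto\nu_\square[f\mathbf 1_{n_\square=n}]$ has expected total variation $O(|\square|^{-1/2})$, and the same holds with $1$ in place of $f$. Comparing both sequences with their averages on intervals of length $\eps|\square|^{1/2}$ gives
\begin{equation}\label{round}
\big\|\Pi_\square f-\nu\big[f\,\big|\,\lfloor Y_\square/\eps\rfloor,\cF_{\square^c}\big]\big\|_2\leq C_M\eps^{1/2}.
\end{equation}

\textbf{Step 4: tensorisation.} With probability $1-o(1)$, the rounded masses of $\square$ and $\square^\circ$ agree. Also $\square^\circ$ is asymptotically independent of $\square^c$. Hence $f'$ is within $\|f-\Pi_\square f\|_2+C_M\eps^{1/2}+o(1)$ of a function of the rounded mass of $\square^\circ$ and of the other blocks. Under a product law the corresponding projections commute, and their squared errors add. So $f$ is within $C\theta+C_{M,\theta}\eps^{1/2}+o(1)$ of a bounded function of the rounded masses and of $O$. Conditioning on $\cF_S$ removes the dependence on $O$, by (G2). The truncation at $\pm1/\eps$ has a cost that vanishes with $\eps$.
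\end{proof}

\subsection{The equilibrium scaling limit}
Let $\ell_n\to\infty$ and $\rho_n\to\rho\in I$. Under $\nu_{\rho_n}$, the field $Y_n(\phi)=\ell_n^{-d/2}\sum_x\phi(x/\ell_n)(\eta_x-\rho_n)$ converges to a white noise $Y$ of variance $\chi=\chi(\rho)$. We say that $F_n\to F$ \emph{strongly} if, for every $\delta>0$, some smooth bounded cylinder function $f$ satisfies $\|F-f(Y)\|_2<\delta$ and $\limsup\|F_n-f(Y_n)\|_2<\delta$. We write $G=\sum_kI_k(G_k)$ for the Wiener chaos expansion, so that $\|G\|_2^2=\sum_kk!\chi^k\|G_k\|_2^2$.

\begin{lemma}\label{lem:OU}
Along a subsequence there is a matrix $c\leq D_\infty\leq C$ such that $F_n\to F$ strongly implies $P_{s\ell_n^2}F_n\to T_sF$ strongly. Here $T_s$ applies $\exp(s\nabla\cdot D_\infty\nabla)$ to each variable of each chaos kernel.
\end{lemma}

\begin{proof}
\textbf{Step 1: existence of a limit.} Let $f$ be a smooth cylinder function. By Lemma \ref{lem:carne} and the dual form of Lemma \ref{lem:compact}, the sequence $P_{s\ell_n^2}f(Y_n)$ is strongly precompact. It is equicontinuous in $s$, because $f(Y_n)$ has Dirichlet form $O(\ell_n^{-2})$. A diagonal argument gives a strongly continuous, symmetric Markov semigroup $T_s$ that commutes with translations. Let $\mathcal E$ be its Dirichlet form.

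\textbf{Step 2: the form on cylinder functions.} Put
\[
s\gamma_s(\phi,\psi)=T_s(Y(\phi)Y(\psi))-Y(\phi)T_sY(\psi)-Y(\psi)T_sY(\phi)+Y(\phi)Y(\psi).
\]
This is the conditional mean of the product of two increments. By reversibility, an increment of $Y_n(\phi)$ is half the difference of a forward and a backward martingale \cite{LZ}. So in the limit the increments have $L^4$ norm at most $C\sqrt s\|\nabla\phi\|_2$, and $\|\gamma_s(\phi,\psi)\|_2\leq C\|\nabla\phi\|_2\|\nabla\psi\|_2$. Let $\gamma$ be a weak limit along a sequence $s\to0$.

By Lemma \ref{lem:carne}, $\gamma(\phi,\psi)$ is measurable with respect to the noise in any neighbourhood of the two supports. If the supports are disjoint, the same lemma gives $T_s(Y(\phi)Y(\psi))=T_sY(\phi)\,T_sY(\psi)+o(s)$ in $L^1$. Moreover $\|(T_s-1)Y(\phi)\|_2^2=o(s)$, as $Y(\phi)$ lies in the form domain. Hence $\gamma(\phi,\psi)=0$ in this case.

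A partition of unity now shows that the chaos kernels of $\gamma(\phi,\phi)$ of order at least two are supported on the diagonal. They therefore vanish. Since $\gamma(\phi,\phi)\geq0$, the first kernel vanishes as well. So $\gamma$ is a deterministic, local, translation-invariant form bounded by $C\|\nabla\phi\|_2^2$. Its Fourier symbol is a polynomial between $0$ and $C|k|^2$, whence $\gamma(\phi,\psi)=2\chi\int\nabla\phi\cdot D_\infty\nabla\psi$ with $0\leq D_\infty\leq C$. By Taylor's formula and the $L^4$ bound, $\mathcal E$ agrees on smooth cylinder functions with the form of the claimed semigroup.

\textbf{Step 3: the domain.} Let $G=T_sf(Y)$. Derivatives of convergent convex functions converge, so the rescaled Dirichlet forms of $P_{s\ell_n^2}f(Y_n)$ tend to $\mathcal E(G)$. By \eqref{round} and (G2), $\Pi_\square$ preserves strong convergence. Its limit acts on kernels as $\mathsf p_\square^{\otimes k}$, where $\mathsf p_\square$ averages over $\square$ and is the identity elsewhere. Thus (G4) gives, for every grid of mesh $\theta$,
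\[
\sum_kk!\chi^k\sum_\square\|(1-\mathsf p_\square^{\otimes k})G_k\|_2^2\leq C\theta^2\mathcal E(G).
\]
Keeping the projection in one variable only shows that $G_k\in H^1$. Next keep only the region where exactly one variable lies in $\square$, and let $\theta\to0$. This gives $\sum_kk!\chi^k\|\nabla G_k\|_2^2\leq C\mathcal E(G)$.

Applied to linear $f$, with $s\to0$, this shows $D_\infty\geq c$. It also shows that $G$ lies in the closure of the cylinder functions in the form norm. Such $G$ span a core of $\mathcal E$, so the two closed forms coincide.
\end{proof}

\subsection{One-step decay}
Write $\|\cdot\|_{p,\rho}$ for the norm of $L^p(\nu_\rho)$.

\begin{lemma}\label{lem:step}
Fix $2\leq p<\infty$. There is $C_0$ such that the following holds for large $A$, all $\ell\geq\ell(A)$ and all $g$ of range $2\ell$.
\begin{enumerate}[label=(\roman*),leftmargin=0.9cm]
\item If $\nu_\rho g=\partial_\rho\nu_\rho g=0$ at some $\rho\in I$, then $\|P_{A^2\ell^2}g\|_{p,\rho}\leq C_0A^{-(d+1)/2}\|g\|_{p,\rho}$.
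\item Let $\nu_\rho g=0$ for all $\rho$, and $\|g\|_{p,\rho}\leq1$ on an interval $I'\subset I$. There are $h_1,\dots,h_d$ of range $C_0\ell$, bounded by $\ell^{2d+3}$, such that $\tilde g=g-\sum_j(1-\tau_{e_j})h_j$ satisfies
\[
\|\tilde g\|_{p,\rho}+\ell^{-1}\|h-\nu_\rho h\|_{p,\rho}\leq C_0,\qquad\|P_{A^2\ell^2}\tilde g\|_{p,\rho}\leq C_0A^{-d-2}
\]
for all $\rho\in I'$ at distance at least $2\ell^{-d/4}$ from the endpoints.
\end{enumerate}
\end{lemma}

\begin{proof}
\textbf{Step 1: passage to the limit.} It suffices to prove the bounds along sequences $\ell_n\to\infty$, $\rho_n\to\rho$, $\|g_n\|_{p,\rho_n}\leq1$, and we may pass to subsequences. Let $(g_n,Y_n)\to(g,Y)$ in law, and put $G=\mathbb E[g|Y]$. By (G2), the kernels $G_k$ are supported in a fixed box in each variable. By Lemma \ref{lem:compact} we may replace $g_n$ by $\mathsf Eg_n$, which is bounded and converges strongly. Applying Lemma \ref{lem:OU} and refining the partition, we obtain
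\begin{equation}\label{limit}
\limsup_n\|P_{A^2\ell_n^2}g_n\|_p\leq\|T_{A^2}G\|_p\leq\sum_k(p-1)^{k/2}\|T_{A^2}I_k(G_k)\|_2.
\end{equation}
The $k$-th term is at most $(CA^{-d/2})^k$. If the moments of $G_k$ of degree less than $j$ vanish, Taylor expansion of its Fourier transform improves this to $C_kA^{-kd/2-j}$.

Let $\mathcal SG(v)=\mathbb E\,G(Y+v)=\sum_k\langle G_k,v^{\otimes k}\rangle$. By (G2), $\nu_{\rho_n+\ell_n^{-d/2}u}[g_n]\to\mathcal SG(u)$ for constants $u$, together with all derivatives in $u$. In case (i) we get $G_0=0$ and $\int G_1=0$. So \eqref{limit} is $O(A^{-d/2-1}+A^{-d})$, which proves (i). In case (ii) we get $\int G_k=0$ for all $k$.

\textbf{Step 2: construction of $h$.} For $1\leq|\alpha|\leq d+2$ let
\[
F_\alpha(\rho)=\chi(\rho)^{-1}\sum_x(x/\ell)^\alpha\Cov_\rho(g,\eta_x).
\]
In the same way, $\ell_n^{-d/2}F_\alpha(\rho_n+\ell_n^{-d/2}u)$ converges with all derivatives to
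\[
f_\alpha(u)=\partial_\eps\mathcal SG(u+\eps x^\alpha)|_{\eps=0}=\sum_kk\langle G_k,x_1^\alpha\rangle u^{k-1},
\]
where $x_1\in\mathbb R^d$ is the first variable of $G_k$. Hence $|f_\alpha^{(j)}(0)|\leq C^{j+1}\sqrt{(j+1)!}$. The sequence $\rho_n$ was arbitrary. So for each $j$ and large $\ell$, the same bound holds for $\ell^{-(j+1)d/2}F_\alpha^{(j)}$, uniformly on $I'$.

Choose $\psi\in C_c^\infty$ with integral one, with vanishing moments of orders $1,\dots,d+2$, and with $\|\psi\|_2$ a small constant. Put $\varsigma=\chi\|\psi\|_2^2$ and $\bar\eta=\ell^{-d}\sum_x\psi(x/\ell)\eta_x$. Let $K_\alpha$ be the primitive, vanishing at $0$, of
\[
\sum_{j\leq n_0}\frac1{j!}\Big(-\frac{\varsigma(\rho)}{2\ell^d}\Big)^jF_\alpha^{(2j)}(\rho),
\]
cut off smoothly to zero within distance $\ell^{-d/4}$ of the endpoints of $I'$. The integer $n_0$ will depend on $A$. Since $\varsigma$ is small, the terms decay geometrically. So for large $\ell$ we have $|K_\alpha^{(i)}|\leq C_i\ell^{id/2}$ for $1\leq i\leq d+3$, with $C_i$ independent of $n_0$. Define
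\[
\tilde g=g-\sum_{1\leq|\alpha|\leq d+2}\frac{\ell^{|\alpha|}}{\alpha!}\prod_i(\tau_{e_i}-1)^{\alpha_i}K_\alpha(\bar\eta).
\]
Removing one difference from each term defines $h$. The $i$-th differences of $\bar\eta-\rho$ are $O(\ell^{-i-d/2})$ in every Lebesgue norm of finite exponent. So the chain rule gives the stated bounds on $\tilde g$ and $h$.

\textbf{Step 3: moments of the limit.} The limit associated with $\tilde g_n$ is
\[
\tilde G=G-\sum_\alpha\frac1{\alpha!}\partial_x^\alpha\,k_\alpha\big(Y(\psi(\cdot-x))\big)\Big|_{x=0},\qquad k_\alpha'=\sum_{j\leq n_0}\frac{(-\varsigma/2)^j}{j!}f_\alpha^{(2j)}.
\]
Let $\bar k_\alpha$ be the convolution of $k_\alpha$ with the centred Gaussian of variance $\varsigma$. Expand this convolution in powers of $\varsigma$. All terms of orders $1,\dots,n_0$ cancel, so $\bar k_\alpha'-f_\alpha=O(2^{-n_0})$, with any fixed number of derivatives.

The kernel $\psi$ reproduces polynomials $v$ of degree at most $d+2$. For such $v$,
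\[
\mathcal S\tilde G(v)=\mathcal SG(v)-\sum_\alpha\frac1{\alpha!}\partial^\alpha_x\bar k_\alpha(v(x))\Big|_{x=0}.
\]
Hence $\mathcal S\tilde G(u)=0$ and $\partial_\eps\mathcal S\tilde G(u+\eps x^\alpha)|_{\eps=0}=f_\alpha(u)-\bar k_\alpha'(u)$.

So for $k\leq5$, all moments of $\tilde G_k$ of degree at most $d+2$ that involve a single variable are $O(2^{-n_0})$. A moment involving two variables requires $k\geq2$ and has degree at least two. The terms $k\geq6$ in \eqref{limit} are $O(A^{-3d})$. Altogether $\|T_{A^2}\tilde G\|_p\leq CA^{-d-2}+C2^{-n_0}$, and we take $n_0$ large.
\end{proof}

\subsection{Proof of Proposition \ref{prop:grad}}
We fix $p$ and a small $\eps$, and prove the bounds in $L^p$ with losses $r^{C\eps}$. Letting $p\to\infty$ and $\eps\to0$ sufficiently slowly with $N$ then gives the statement.

\textbf{Step 1: the cascade.} Run the cascade with root $w_i$, $S=\{0\}$, a large fixed $\ell$, $A=B^{1-\eps}$ and $q=(1-2\eps)(d+2)$. Take $\ell_J\asymp r^{1-\eps}$ and $\ell_{J'}\asymp r$ with $\ell_{J'}\leq r/2$. The rule is $\cQ g=\sum_k(1-\tau_{e_k})h_k$ from Lemma \ref{lem:step}(ii). It applies at every node, because all the semigroups preserve all $\nu_\rho$. The norm at level $j$ is $\sup_{\rho\in I_j}\|\cdot\|_{p,\rho}$. The intervals $I_j$ start from a slight enlargement of $I$, lose $2\ell_j^{-d/4}$ at each end in each step, and all contain $I$.

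For an inner node of level $j$ we have $\tilde g=P^\Lambda_{t_j}\tilde g-\cL_\Lambda\int_0^{t_j}P^\Lambda_s\tilde g\,ds$. Let $V_i'$ be the sum of these integrals over all inner nodes. Let $h^{(j)}$ be the sum of the potentials of the nodes of level $j$; it does not depend on $r$. By \eqref{tree} and \eqref{boundary},
\begin{equation}\label{first}
w_i+\cL V_i'=\sum_k(1-\tau_{e_k})\sum_{j<J}h^{(j)}_{ik}+g_i',\qquad\|g'\|_p\lesssim r^{-d-2+C\eps},\qquad\|h^{(j)}-\nu_\rho h^{(j)}\|_p\lesssim\ell_j^{1-q}.
\end{equation}
Splitting $P^\Lambda_s$ along the boxes $\Lambda_j$ and using Lemma \ref{lem:carne}, we can write $V'$ as a sum of centred functions of range $2\ell_j$ and norm $O(\ell_j^{2-q})$. Together with \eqref{MZ}, this gives (a) and the first two bounds in (c) for $V'$ and $g'$. Supremum norms stay below $r^{C(d)}$: in each generation we add a term of polynomial size and at most double the result.

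\textbf{Step 2: the coefficients.} Let $\Phi_r=\sum_{j<J}\nu_\rho h^{(j)}$. By (G2), $|\partial_\rho^k\nu_\rho h^{(j)}|\lesssim\ell_j^{1+kd/2-q}$ for $k\geq1$. This is summable for $k\leq2$. Interpolating with $k=3$, we find that $\Phi_r'$ converges in $C^{1,\alpha}(I)$. Its uniform distance from the limit is $O(r^{-d/2-1+C\eps})$.

Define $\xi$ from $V'$ as in (c), and let $\xi^0$ be the same expression with $V=0$. Write $\langle\xi,\xi'\rangle=\frac12\sum_k\nu_\rho[c_{0,e_k}\xi^k\xi'^k]$ and $\mathcal Gf=(\sum_y\nabla_{0,e_k}\tau_yf)_k$. Take the covariance of \eqref{first} with $\sum_xx_j\eta_x$, and with $\sum_x\tau_xf$ for local $f$. By reversibility,
\[
\langle\xi_i,\xi_j^0\rangle=\chi\Phi'_{r,ij}+O(r^{d/2+1}\|g'\|_2),\qquad\langle\xi_i,\mathcal Gf\rangle=-\sum_x\Cov_\rho(g_i',\tau_xf).
\]
The last expression is $O(r^{-2+C\eps})$ for $f=V_j'$. Therefore $\langle\xi_i,\xi_j\rangle=\chi\Phi'_{r,ij}+O(r^{-1})$. It also tends to zero for every fixed $f$. By convexity, $v\cdot V'$ is then a minimising sequence in \eqref{GK}. So $\Phi_r'\to D$, which proves the regularity of $D$ and the last claim in (c). After adding a constant to the potential, we also have $|\Phi_r-\Phi|\lesssim r^{-d/2-1+C\eps}$.

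\textbf{Step 3: linearisation of the potential.} Let $n=r^{1/(4d+10)}$ and $m=n^{1/(2d+10)}$. Split $\sum_{j<J}h^{(j)}=h^\flat+h^\sharp$, where $h^\flat$ collects the levels with $\ell_j\leq m$. Let $\Lambda'$ be a box of radius of order $n^{1+\eps}$, and set
\[
W=\int_0^{n^2}P_s^{\Lambda'}h^\flat\,ds,\qquad U=P^{\Lambda'}_{n^2}h^\flat+h^\sharp,\qquad V_i=V_i'+\sum_k(1-\tau_{e_k})W_{ik}.
\]
Then \eqref{FD} holds, and $g-g'$ is negligible as in \eqref{boundary}. The term added to $V'$ is a discrete gradient, so it leaves $\xi$ unchanged. Its range and its norm are $O(n^2)$, so (a) and (c) persist.

It remains to prove (b). Fix $\rho$, let $b=\partial_\rho\nu_\rho h^\flat$, and put $f=h^\flat-\nu_\rho h^\flat-b(\eta_0-\rho)$. This function has range $O(m)$ and norm $O(1)$. The hypothesis of Lemma \ref{lem:step}(i) holds for $f$ and is preserved by all the semigroups. Run the cascade with root $f$, rule $\cQ=0$ and exponent $d/2+1/4$, from scale $Cm$ to scale $cn$. Every branch uses a total time of at most $n^2$. By \eqref{tree} and contractivity, $\|P^{\Lambda'}_{n^2}f\|_p\lesssim(m/n)^{d/2+1/4}$. Now write
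\begin{align*}
U-\Phi(\rho)-D(\rho)(\eta_0-\rho)={}&P^{\Lambda'}_{n^2}f+(h^\sharp-\nu_\rho h^\sharp)+(b-D(\rho))(\eta_0-\rho)\\
&+b(P^{\Lambda'}_{n^2}\eta_0-\eta_0)+(\Phi_r-\Phi)(\rho),
\end{align*}
and sum the translates against $\psi$. By \eqref{MZ} and \eqref{first}, each of the first three terms contributes at most $m^{-1}r^{C\eps}$. By conservation of mass and Lemma \ref{lem:carne}, the fourth term is, up to a negligible error, the discrete divergence of a function whose range and norm are $O(n^2)$. After summation by parts it contributes $\prec n^{d+2}/\ell$. The last term contributes $O(R^{d/2}r^{-d/2-1+C\eps})$, which is a negative power of $N$ because $d(d+3)<(d+2)^2$. This proves (b). \qed

\end{document}
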